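\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\disc}{\operatorname{disc}}
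\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}

\begin{document}

\title[Linear spaces on two quadrics]{On the number of rational linear spaces on an intersection of two quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $(r-1)$-planes on a smooth intersection of two quadrics in $\PP^{2r+2}$ form a Fano variety of dimension $2r$.
For every $r\ge2$ we prove the upper bound $O(B^{1+\epsilon})$ of Batyrev and Manin for its rational points
in the generic case, where the Picard rank over $\Q$ is one. No exceptional set is needed.
The result comes from an estimate for the number of rank one modules over a quaternion order on the projective line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The linear growth conjecture of Batyrev and Manin \cite{BM} asserts that a Fano variety over $\Q$ has a dense open subset with
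$O(B^{1+\epsilon})$ rational points of anticanonical height at most $B$.
In high dimension the known cases mostly depend on a large group of automorphisms, or on having few equations in many variables.
In this paper we prove the conjecture for a classical series of varieties which have neither feature.

To state the result, let $X\subset\PP^{2r+2}$ be a smooth complete intersection of two quadrics $q_0=q_1=0$ over $\Q$.
Let $F$ be the variety of $r$-dimensional vector subspaces $W$ on which $q_0$ and $q_1$ vanish.
It is a smooth Fano variety of dimension $2r$, and its Pl\"ucker embedding is anticanonical \cite{Re,AC}.
Denote the corresponding height by $H(W)$.
The pencil $t_0q_0+t_1q_1$ has $2r+3$ singular members, each of which carries two families of maximal linear subspaces.
We assume the following.
\begin{equation}\label{eq: hyp}
\parbox{0.8\textwidth}{For every singular member of the pencil, the two families are conjugate over the field of definition of that member.}
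\end{equation}
This holds whenever the Galois group of the $r$-planes of $X$ is the whole of $W(D_{2r+3})$.
By the description of the Picard group in \cite{AC}, it says that $F$ has Picard rank one over $\Q$. (We will only use the form \eqref{eq: hyp}.)

\begin{theorem}\label{thm: main}
Let $r\ge2$ and assume \eqref{eq: hyp}. Then, for every $\epsilon>0$,
\[
\#\{W\in F(\Q)\mid H(W)\le B\}\ll_{X,\epsilon}B^{1+\epsilon}.
\]
\end{theorem}

The bound applies to all of $F(\Q)$. We do not obtain a lower bound or an asymptotic formula.

For comparison, the dimension growth theorem \cite{Sa} gives the exponent $2r+\epsilon$.
The circle method counts linear spaces when the number of variables grows at least quadratically with $r$ \cite{Br}, whereas here it is $2r+3$.
The series starts at $r=1$ with the quartic del Pezzo surfaces.
For these, Salberger obtained the exponent $3/2+\epsilon$ \cite{Sa}, and Glas and Hochfilzer obtained $5/4+\epsilon$ under a hypothesis on ranks of elliptic curves \cite{GH}.
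Linear growth for surfaces with a conic bundle is due to Salberger; see \cite{BSJ,BS}.
Our proof also applies to $r=1$, but we make no claim of priority in that case.

The argument runs as follows. A point $W$ determines a graded module of rank one over a fixed quaternion order on $\PP^1$.
Its part of degree $n$ is a lattice of rank about $4n$ and covolume $O(B^{1/2})$.
A shortest vector identifies the module with a left ideal, whose norm is a binary form $g$ of degree about $2n$ and size about $B^{1/(4n)}$.
There are roughly $B^{1/2}$ such forms. For irreducible $g$, the ideal is a point of height about $B$ on a conic over the number field defined by $g$.
A gap principle allows $B$ such points. Using the minimality of the vector and the class number formula we reduce this to $B^{1/2}$.
Every loss along the way is of the form $B^{O(1/n)}$, and we take $n$ large.

Several ingredients are classical. Over $\bar\Q$, the variety $F$ is a moduli space of parabolic bundles on $\PP^1$ by Casagrande \cite{Ca}.
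The modules that we use are spinor sheaves (cf.~\cite{Ad}), transported by the Morita equivalence attached to hyperbolic reduction \cite{ABB}.
For the dictionary between conic bundles and quaternion orders see \cite{CI}.
Passing to zero-cycles of large degree on a conic bundle goes back to Colliot-Th\'el\`ene and Coray \cite{CTC}.
Counting bundles through their sections is a known approach to Siegel's formula over finite fields \cite{GL}.

In \S\ref{sec: orders} we introduce the orders and the heights of their ideals.
The counting theorem for modules is stated in \S\ref{sec: statement}.
A local estimate is proved in \S\ref{sec: local}. It is used in \S\ref{sec: reduced} to count \emph{reduced} ideals, which is the heart of the matter
(Proposition \ref{prop: irred}). The counting theorem is proved in \S\ref{sec: pfmod}, and Theorem \ref{thm: main} is deduced from it in \S\ref{sec: pfmain}.

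\section{Quaternion orders on the projective line}\label{sec: orders}

\subsection{General notation}
A form means a binary form in $t=(t_0,t_1)$. It is primitive if its coefficients are coprime integers.
We write $\norm b$ for the Euclidean norm of the coefficients of a form, or of a vector of forms.

Implied constants may depend on the fixed data and on the degrees of all the forms involved, but never on a place of $\Q$.
In contrast, the letter $c$ denotes an exponent which is \emph{independent of the degrees}. Its value may change from line to line.

By the lemmas of Gauss and Gelfond, for a primitive form $g$ and a rational vector of forms $b$,
\begin{equation}\label{eq: gauss}
gb\text{ is integral}\iff b\text{ is integral},\qquad \norm{gb}\asymp\norm g\,\norm b.
\end{equation}
The height $H(U)$ of a subspace $U\subset\Q^k$ is the covolume of $U\cap\Z^k$. By \cite[Lemma I.8A]{Sch},
\begin{equation}\label{eq: submod}
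H(U+U')H(U\cap U')\le H(U)H(U').
\end{equation}

Put $\cO_p=\Z_p$ and $\cO_\infty=[-1,1]$. A \emph{body} is a $\Z_p$-lattice, or a symmetric convex body at $\infty$.
On the completions of a $\Q$-vector space we use the Haar measures given by a rational basis. Their product does not depend on the basis.
Thus, $H(U)$ is comparable to the product over all places $v$ of the volumes of the images of $\cO_v^k$ in $(\Q^k/U)\otimes\Q_v$.
For a body $\Omega$ and a subspace $U$ we have
\begin{equation}\label{eq: slice}
\vol(\Omega\cap U)\vol(\Omega\bmod U)\asymp\vol\Omega.
\end{equation}
This is an equality at a finite place. For the real place see \cite{RS}.

\subsection{}\label{sec: order}
Fix positive integers $e_1,e_2,e_3$ with sum $d$ and maximum $e$.
Let $G$ be a symmetric $3\times3$ matrix of integral forms with $\deg G_{ij}=d-e_i-e_j$. We assume that $f=\det G$ is squarefree and that
\begin{equation}\label{eq: nonsplit}
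\text{for each root $\theta$ of $f$, the rank two form $G(\theta)$ does not factor over $\Q(\theta)$.}
\end{equation}
Let $\cA$ be the even Clifford algebra over $\Q[t]$ of the ternary form with Gram matrix $G$ in a basis $v_1,v_2,v_3$.
It has the basis $1,\omega_1,\omega_2,\omega_3$, where $\omega_1=v_2v_3-G_{23}$ and so on cyclically.
We grade it by $\deg\omega_i=e_i$. The $\Z[t]$-span $\cA(\Z)$ of this basis is a subring.
The Gram matrix of the reduced norm $\Nrd b=b\bar b$ is $\operatorname{diag}(1,\operatorname{adj}G)$.

We identify saturated graded modules with sheaves on $\PP^1_\Q$.
At a closed point with uniformizer $\pi$ and residue field $K$, the completion of $\cA$ is of one of three kinds.
\begin{enumerate}
\item The ring $M_2(K[[\pi]])$.
\item The ring $K[[\pi]]$ tensored with a quaternion division algebra over $K$.
\item At a root of $f$, a noncommutative discrete valuation ring whose radical has square $(\pi)$ and whose residue field is quadratic over $K$.
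\end{enumerate}
For the last kind, diagonalize $G$ and use \eqref{eq: nonsplit}. In particular, $\cA$ has no zero divisors.

An ideal will mean a nonzero sheaf of left ideals. We call an ideal $J$ \emph{cyclic} if $\cA/J$ is supported at points of the first kind
and its stalks are column modules $(K[[\pi]]/\pi^k)^2$. Its \emph{norm} is the primitive form $g$ which vanishes to order $k$ at each of these points.
If $g_1\mid g$, then $J[g_1]=J+g_1\cA$ is cyclic of norm $g_1$.

For any form $g$ and $n\ge\deg g+e-1$, the space $\cA_n$ maps onto the sections of $\cA/g\cA$.
Hence, on ideals containing $g\cA$, taking the part of degree $n$ respects sums, intersections and codimensions.
For $J$ cyclic with norm $g$ of degree $N$ we define
\[
\sH(J)=H(J_{N+e})\ge1.
\]

\subsection{}\label{sec: bodies}
Let $g$ be a primitive form of degree $N\ge1$ and let $M=\norm g$.
Let $Y\subset\PP^1_\Q$ be its zero scheme, $K=\Gamma(Y,\cO_Y)$ and $\cB=\Gamma(Y,\cA)$.

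For each place $v$ choose $j\in\{0,\dots,N\}$ maximizing $|g(-j,1)|_v$, and put
\[
g_v=g(-j,1),\qquad\mu_v=t_0+jt_1,\qquad\tau_v=t_1/\mu_v\in K.
\]
By interpolation, $|g_\infty|\asymp M$ and $|g_p|_p\asymp1$, with $|g_p|_p=1$ for $p>N$.
Therefore, $\tau_v$ satisfies the monic equation $g/(g_v\mu_v^N)=0$, whose coefficients are $v$-adically bounded.
For a homogeneous element $b$ other than $g$ we write $b_v=b/\mu_v^{\deg b}$. Define the bodies
\[
R_v=\sum_{j<N}\cO_v\tau_v^j\subset K_v,\qquad L_v=R_v\oplus\bigoplus_iR_v\omega_{i,v}\subset\cB_v.
\]

Write $\Omega_v\prec\Omega_v'$ if $\Omega_v\subset x_v\Omega'_v$ for scalars with $|x_v|_v\ll1$ and $x_p=1$ for $p>N$.
Then $R_vR_v\prec R_v$ and $L_vL_v\prec L_v$. For $n\ge N+e-1$, the image of $\cA_n(\cO_v)$ modulo $g$ is comparable to $\mu_v^nL_v$ in both directions.

If $\phi$ is a form coprime to $g$, then $\Nm_{K/\Q}\phi_v=\pm\Res(g,\phi)/g_v^{\deg\phi}$. Hence
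\begin{equation}\label{eq: product}
\prod_v|\Nm\phi_v|_v\asymp M^{-\deg\phi},\qquad\prod_v\vol R_v\asymp M^{1-N}.
\end{equation}
For the second relation, fix a linear form $\mu$ coprime to $g$. The body $R_v$ is comparable to $(\mu/\mu_v)^{N-1}$ times the $\cO_v$-span of the
rational basis $t_0^it_1^{N-1-i}/\mu^{N-1}$.

\begin{lemma}\label{lem: hilbert}
Let $J$ be cyclic of norm $g$ and let $T=\Gamma(\cA/J)$. Let $V(J)$ be the product over $v$ of the volumes of the images of $L_v$ in $T_v$. Then,
\[
V(J)\asymp\sH(J)M^{-2(N+e)},\qquad H(J_n)\asymp\sH(J)M^{2(n-N-e)}\quad(n\ge N+e).
\]
\end{lemma}

\begin{proof}
Division by $\mu^n$ identifies $\cA_n/J_n$ with $T$, which is free of rank two over $K$.
The image of $\cA_n(\cO_v)$ is comparable to that of $(\mu_v/\mu)^nL_v$.
By \eqref{eq: product}, $H(J_n)\asymp V(J)M^{2n}$. Both assertions follow.
\end{proof}

\begin{lemma}\label{lem: super}
If $J$ is cyclic of norm $g_1g_2$, then $\sH(J[g_1])\,\sH(J[g_2])\ll\sH(J)$.
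\end{lemma}

\begin{proof}
Let $N_i=\deg g_i$, $n=N_1+N_2+e$ and $k=\dim\cA_{N_2+e}$.
We have $J+g_1\cA=J[g_1]$ and $J\cap g_1\cA=g_1J[g_2]$. By Lemma \ref{lem: hilbert} and \eqref{eq: gauss},
the parts of degree $n$ of $J[g_1]$, $g_1J[g_2]$ and $g_1\cA$ have heights comparable to
\[
\sH(J[g_1])\norm{g_1}^{2N_2},\qquad\sH(J[g_2])\norm{g_1}^{k-2N_2},\qquad\norm{g_1}^k,
\]
respectively. Now apply \eqref{eq: submod}.
\end{proof}

\section{Statement of the counting theorem}\label{sec: statement}

Fix $\nu\in\{0,1\}$. By a \emph{module of rank one} we mean a saturated graded left $\cA$-module $E$ with a pairing
$\sprod\cdot\cdot:E_n\times E_m\to\cA_{n+m-\nu}$ of the following kind. Locally on $\PP^1$, the module $E$ is free on one generator $u$, and
\[
\sprod{xu}{yu}=\varepsilon\,x\bar y
\]
for a scalar unit $\varepsilon$. In particular, $\sprod aa$ is a nonzero form for every nonzero homogeneous $a$.

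\begin{definition}\label{def: family}
An \emph{admissible family} is a set of modules $E$ of rank one, each equipped with lattices $E_n(\Z)\subset E_n$, Euclidean norms on the spaces $E_n\otimes\R$
and a number $D(E)>0$, subject to the following conditions. All constants are independent of $E$.
\begin{enumerate}
\item\label{M1} We have $\norm{\sprod ba}\ll\norm b\,\norm a$. If $a$ and $b$ are integral, then $\sprod ba$ has bounded denominator.
\item\label{M2} We have $\cA(\Z)E(\Z)\subset E(\Z)$ and $\norm{xa}\ll\norm x\,\norm a$. Moreover, \eqref{eq: gauss} holds for $b\in E_n$.
\item\label{M3} There is $n_0\ge1$ such that for $n\ge n_0$ we have $|\dim E_n-4n|\le n_0$ and the covolume of $E_n(\Z)$ is $\ll D(E)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm: modules}
Let $D\ge1$. The members $E$ of an admissible family with $D(E)\le D$ fall into $O_\epsilon(D^{2+\epsilon})$ isomorphism classes of $\cA$-modules,
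up to a shift of the grading.
\end{theorem}

\section{Bounding the local densities}\label{sec: local}

\subsection{}
We first record an integrability property of the resultant.

\begin{lemma}\label{lem: resultant}
Let $0<s<1$. The integral of $|\Res(x,y)|_v^{-s}$ over the forms $x,y$ of degrees $N,N-1$ with coefficients in $\cO_v$ is bounded in terms of $N$ and $s$.
\end{lemma}

\begin{proof}
For $N=1$ the resultant is $y$. Let $N>1$. The resultant has degree $N$ in the $N$ coefficients of $y$.
Summing a geometric series, we may restrict to those $y$ whose largest coefficient is $\asymp1$.
After one of $N$ fixed unimodular substitutions, the leading coefficient of $y$ is $\asymp1$.
The remainder $x'$ of $x$ modulo $y$ then ranges over a bounded set with bounded density, and $|\Res(x,y)|_v\asymp|\Res(y,x')|_v$.
We conclude by induction.
\end{proof}

\subsection{}\label{sec: setup}
Assume now that $g$ is irreducible and is the norm of a cyclic ideal. Thus, $K$ is a number field, $g\nmid f$, and we may fix an isomorphism $\cB\simeq M_2(K)$.
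Let $T=K^2$. Let $T_v^*$ be the set of vectors of $T_v$ which are nonzero in every field factor of $K_v$. Put
\[
V_v(\eta)=\vol(L_v\eta),\qquad\sigma_v=\int_{K_v}\frac{ds}{V_v((1,s))}.
\]
The measure $d\eta/V_v(\eta)$ on $T_v^*$ is invariant under $K_v^\times$. Its quotient by $du/|\Nm u|_v$ has total mass $\sigma_v$.

Let $\mathbf i$ and $\mathbf i'$ be integral combinations of the three elements $\mu^{e-e_k}\omega_k$, where $\mu=\mu_\infty$, and let $\mathbf j=\mathbf i\mathbf i'-\mathbf i'\mathbf i$.
Then $\mathbf i$ and $\mathbf j$ anticommute, and $\alpha=\mathbf i^2$ and $\beta=\mathbf j^2$ are forms of degrees $2e$ and $4e$.
Since $g\nmid f$, the resultant of $g$ and $\alpha\beta$ is a nonzero polynomial in the six coefficients.
We may therefore choose these to be $O(1)$, with $\alpha\beta$ coprime to $g$.

Let $\Delta_v=\disc(g)/g_v^{2N-2}$ be the discriminant of $\tau_v$.

\begin{proposition}\label{prop: local}
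For every place $v$,
\[
\sigma_v\vol R_v\ll|\Nm(\alpha_v\beta_v)|_v^{-3}\,|\Delta_v|_v^{-1/N}.
\]
\end{proposition}

\begin{proof}
We drop the subscript $v$. Note that $|\Nm(\alpha\beta)|$ and $|\Delta|$ are $\ll1$.
The left-hand side does not depend on the Haar measure of $K$, so we use the one given by the basis $\tau^j$.
It is self-dual for the character $\psi$ obtained by composing the standard character of $\Q_v$ with the coefficient of $\tau^{N-1}$.

Let $\lambda=|dy/d\Nrd y|$ be the Leray measure on the cone $\Nrd y=0$ in $\cB$.
Parametrize the cone by the matrices with columns $-s\eta'$ and $\eta'$. Then $\lambda=ds\,d\eta'$.
For fixed $s$ these matrices form the annihilator of $(1,s)$. Hence, by \eqref{eq: slice},
\[
\sigma\asymp\lambda(L)/\vol L.
\]
This ratio does not depend on the Haar measure of $\cB$. We compute it in the coordinates attached to $1,\mathbf i,\mathbf j,\mathbf{ij}$.
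Let $L^0=R+R\mathbf i+R\mathbf j+R\mathbf{ij}$. Taking traces against this basis we see that $L^0\prec L\prec(2\alpha\beta)^{-1}L^0$. By homogeneity,
\begin{equation}\label{eq: diag}
\sigma\ll|\Nm(\alpha\beta)|^{-2}\lambda(L^0).
\end{equation}

For a nondegenerate quadratic form $Q$ in four variables and a Schwartz--Bruhat function $\Phi$, the Leray integral of $\Phi$ over $Q=0$
equals $\int\bigl(\int\Phi(y)\psi(zQ(y))\,dy\bigr)dz$, and the outer integral converges absolutely \cite{We}.
Let $\varphi$ be the characteristic function of $R$ (at $\infty$, a smooth majorant supported in $2R$) and let $\gamma(z)=\int\varphi(x)\psi(zx^2)\,dx$.
By H\"older's inequality,
\[
\lambda(L^0)\le\int_K\gamma(z)\gamma(-\alpha z)\gamma(-\beta z)\gamma(\alpha\beta z)\,dz\le|\Nm(\alpha\beta)|^{-1/2}\int_K|\gamma(z)|^4\,dz.
\]
The last integral is a Leray integral for $x_1^2+x_2^2-x_3^2-x_4^2$. Write this form as $xx'+yy'$ and integrate first over $(x',y')$, using \eqref{eq: slice}. We get
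\[
\int_K|\gamma(z)|^4\,dz\ll I(1),\qquad\text{where }I(s)=\int_{R^2}\vol(xR+yR)^{-s}\,dx\,dy.
\]
In view of \eqref{eq: diag}, it remains to show that $I(1)\ll|\Delta|^{-1/N}$.

Represent $x$ and $y$ by bounded polynomials in $\tau$ of degrees at most $N$ and $N-1$, averaging over the extra coefficient of $x$.
The bounded combinations $xx'+yy'$ with $\deg x'<N-1$ and $\deg y'<N$ form a bounded body of volume $\asymp|\Res(x,y)|$ in the space of polynomials of degree $<2N-1$.
Its projection to $K$ is $\prec xR+yR$. By \eqref{eq: slice}, $\vol(xR+yR)\gg|\Res(x,y)|$. Lemma \ref{lem: resultant} gives $I(s)\ll_s1$ for $0<s<1$.

On the other hand, let $\mathfrak o$ be the product of the unit balls of the field factors $K_w$ of $K$.
By Cramer's rule, $\Delta\mathfrak o\prec R\prec\mathfrak o$. Therefore,
\[
\vol(xR+yR)\gg|\Delta|^N\vol(\mathfrak o)\prod_w\max(|x|_w,|y|_w).
\]
The power $-3/2$ of the last product has bounded mean on $\mathfrak o^2$. Thus, $I(3/2)\ll|\Delta|^{-2N}$.
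Interpolating by H\"older's inequality between $s=3/2$ and $s=1-1/(4N^2)$, we obtain the required bound.
\end{proof}

\section{Reduced ideals}\label{sec: reduced}

\subsection{}
The following notion will express the minimality of a vector.

\begin{definition}
Let $\rho\ge1$. A cyclic ideal $J$ with irreducible norm $g$ of degree $N$ is \emph{$\rho$-reduced} if $\norm b\ge\norm g/\rho$ for every nonzero integral $b\in J_{N+d-2}$.
A general cyclic ideal $J$ is $\rho$-reduced if $J[g_1]$ is $\rho$-reduced for every irreducible factor $g_1$ of its norm.
\end{definition}

We keep the notation of \S\ref{sec: setup}. The cyclic ideals of norm $g$ are the annihilators $J_\xi$ of the lines $K\xi\subset T$, and $V(J_\xi)=\prod_vV_v(\xi)$.

\begin{lemma}\label{lem: points}
Suppose that $J_\xi$ is $\rho$-reduced. Let $\Omega_v\prec L_v\xi$ for all $v$. Then,
\[
\#\Bigl(T\cap\prod_v\Omega_v\Bigr)\ll\rho^{cN}V(J_\xi).
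\]
\end{lemma}

\begin{proof}
We may assume that each $\Omega_v$ is a bounded dilate of $L_v\xi$ containing it. Let $\Gamma$ be the lattice $T\cap\prod_p\Omega_p$.
Let $\phi\ne0$ be in the dual lattice and let $\delta=\sup_{\Omega_\infty}|\phi|$. We claim that $\delta\gg\rho^{-c}$.

For a section $h$ of $\cO_Y(N-2)$, let $\res h\in\Q$ be the sum of the residues of $h(t_0\,dt_1-t_1\,dt_0)/g$ along $Y$.
For $x\in K_v$, the number $g_v\res(x\mu_v^{N-2})$ is, up to sign, the coefficient of $\tau_v^{N-1}$ in $x$.
There is a unique section $y\ne0$ of $\cA(N-2)$ on $Y$ such that
\[
\phi(b\xi)=\res\tr(b\bar y),\qquad b\in\cB.
\]
The annihilator of $\xi$ in $\cB$ is its own orthogonal complement for the norm form. Hence, $y$ annihilates $\xi$.

The body $R_v$ is comparable to its dual with respect to the coefficient of $\tau_v^{N-1}$.
Also, $f$ times the inverse of the Gram matrix of $\Nrd$ has integral entries.
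Consequently, a bounded integer multiple $y'$ of $fy$ lies in $\mu_p^{N+d-2}L_p$ for all $p$, and in $O(\delta M)\mu_\infty^{N+d-2}L_\infty$.
Since $d-2\ge e$, this means that $y'$ is a nonzero vector of length $\ll\delta M$ in the quotient lattice
\[
(J_\xi)_{N+d-2}(\Z)\big/g\cA_{d-2}(\Z).
\]
Let $k=1+\dim\cA_{d-2}$. The inverse image of $\Z y'$ has rank $k$ and covolume $\ll\delta M^k$.
By Minkowski's theorem it contains a nonzero vector of length $\ll\delta^{1/k}M$. As $J_\xi$ is $\rho$-reduced, $\delta\gg\rho^{-k}$, which is our claim.

By Mahler's transference theorem \cite[Ch.~VIII]{Cas}, all successive minima of $\Omega_\infty$ with respect to $\Gamma$ are $\ll\rho^k$.
The number of points of $\Gamma$ in $\rho^k\Omega_\infty$ is therefore at most a constant times its volume divided by the covolume of $\Gamma$.
This is $\ll\rho^{2kN}V(J_\xi)$.
\end{proof}

\begin{proposition}\label{prop: irred}
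Let $g$ be primitive and irreducible of degree $N$, and let $M=\norm g$. The number of $\rho$-reduced cyclic ideals $J$ of norm $g$ with $\sH(J)\le H$ is
\[
\ll HM^{c-N}\rho^{cN}.
\]
\end{proposition}

\begin{proof}
Let $\Xi$ be the set of lines $K\xi$ for which $J_\xi$ is $\rho$-reduced and $V/2<V(J_\xi)\le V$.
By Lemma \ref{lem: hilbert} and dyadic summation, it is enough to show that
\begin{equation}\label{eq: Xi}
\#\Xi\ll VM^{N+c}\rho^{cN}.
\end{equation}
Let $S$ consist of $\infty$, the primes $p\le N$ and the prime divisors of $2\disc(g)\Res(g,f)$.
This integer is $M^{O(N)}$ up to a constant. By the divisor bound, a product of $\#S$ implied constants is $\ll M$.
For $p\notin S$, the ring $R_p$ is the maximal order of $K_p$ and $L_p$ is a maximal order of $M_2(K_p)$.

We thicken each $\xi\ne0$ to an adelic set $\mathcal G(\xi)=\prod_v\mathcal G_v(\xi)$. For $p>N$ take
\[
\mathcal G_p(\xi)=\{\eta\mid L_p\eta=L_p\xi\}.
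\]
At the other places take $\mathcal G_v(\xi)=(1+x_vL_v)\xi$, with a nonzero scalar $x_v$ which is small in terms of $N$.
In both cases, $L_v\eta\prec L_v\xi\prec L_v\eta$ for $\eta\in\mathcal G_v(\xi)$. (In the second case this follows by summing a geometric series.)

For $p\notin S$, the set $\mathcal G_p(\xi)$ has density at least $(1-p^{-2})^N$ in $L_p\xi$.
For $v\in S$ its density is $\gg1$. (If $p>N$, note that it contains $L_p^\times\xi$, and that the units of a $\Z_p$-algebra of rank $4N$ have density at least $4^{-4N}$.) Thus,
\[
\vol\mathcal G(\xi)\gg M^{-1}V(J_\xi).
\]

Let $\mathcal T$ be the restricted product of the $T_v^*$ with respect to the primitive vectors. For $\eta\in\mathcal T$ put
\[
\Theta(\eta)=\#\{\xi\mid K\xi\in\Xi,\ \eta\in\mathcal G(\xi)\}.
\]
This function is $K^\times$-invariant. Unfolding gives
\begin{equation}\label{eq: lower}
\int_{K^\times\backslash\mathcal T}\Theta(\eta)\,d\eta\gg M^{-1}V\,\#\Xi.
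\end{equation}
If $\xi$ and $\xi'$ are both counted by $\Theta(\eta)$, then $\xi'\in L_v\xi'\prec L_v\xi$ for all $v$. By Lemma \ref{lem: points},
\begin{equation}\label{eq: sup}
\Theta(\eta)\ll\rho^{cN}V.
\end{equation}

It remains to bound the volume of the support of $\Theta$. On this set, $\prod_vV_v(\eta)\asymp V$.
Multiplying $\eta$ by an idele $u$ multiplies this product by $|u|^2$.
Integrate first over the orbits of the ideles of $K$, with the convergence factors $\kappa_\infty=1$ and $\kappa_p=\prod_{\mathfrak p\mid p}(1-\Nm\mathfrak p^{-1})$.
For the resulting measure, the group of idele classes of norm one has volume $\Res_{s=1}\zeta_K(s)$ \cite{Ta}.
Hence, the support has volume
\[
\ll V\cdot\Res_{s=1}\zeta_K(s)\cdot\prod_v\kappa_v\sigma_v
\]
in $K^\times\backslash\mathcal T$. By Landau's bound (see \cite{Lo}), the residue is $\ll(\log3|\disc K|)^{N-1}\ll M$.

For $p\notin S$, integration over the primitive vectors of an $L_p$-stable lattice gives
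\[
\kappa_p\sigma_p\vol R_p=\prod_{\mathfrak p\mid p}(1-\Nm\mathfrak p^{-2})\le1.
\]
For $v\in S$ we use Proposition \ref{prop: local}. The numbers $|\Nm(\alpha_p\beta_p)|_p$ and $|\Delta_p|_p$ are at most one outside $S$.
Their products over all places are $\asymp M^{-6e}$ and $\asymp M^{2-2N}$, respectively.
Together with \eqref{eq: product} this yields $\prod_v\kappa_v\sigma_v\ll M^{N+c}$.

The support of $\Theta$ therefore has volume $\ll VM^{N+c}$. Combining this with \eqref{eq: lower} and \eqref{eq: sup} we obtain \eqref{eq: Xi}.
\end{proof}

\subsection{}
For repeated factors of the norm, a gap principle suffices.

\begin{lemma}\label{lem: jets}
Let $g$ be irreducible and let $J$ be cyclic of norm $g^k$, $k\ge1$.
The number of cyclic ideals $J'\subset J$ of norm $g^{k+1}$ with $\sH(J')\le H$ is $\ll H/\sH(J)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: super} we may assume that $H\gg\sH(J)$. Let $N=\deg g$ and $n=(k+1)N+e$.
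The module $J/gJ$ is isomorphic to $M_2(K)$, and $J'/gJ$ is a simple submodule.
Hence, the ideals $J'$ give pairwise complementary subspaces of dimension $2N$ in $U=J_n/(gJ)_n$.

In the Grassmannian of the Euclidean space $U\otimes\R$, these subspaces lie on a linear transform of a standard copy of $\PP^1(K\otimes\R)$.
This is a semialgebraic set of dimension $N$ and bounded complexity. For $0<\delta\le1$ it is covered by $O(\delta^{-N})$ balls of radius $\delta$ \cite[Ch.~5]{YC}.

Suppose that $J'\ne J''$ give subspaces in the same ball. All $2N$ principal angles between them are $\ll\delta$,
and their lattices span a full sublattice of the quotient lattice in $U$. Comparing covolumes, we get
\[
\delta^{2N}H(J'_n)H(J''_n)\gg H(J_n)H((gJ)_n)\gg\sH(J)^2.
\]
The last step uses Lemma \ref{lem: hilbert} and \eqref{eq: gauss}. This is impossible when $\delta^N$ is a small constant times $\sH(J)/H$.
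\end{proof}

\begin{corollary}\label{cor: count}
Let $H,M\ge1$. The number of $\rho$-reduced cyclic ideals $J$ with $\sH(J)\le H$, whose norm $g$ satisfies $\deg g\le N$ and $\norm g\le M$, is
$\ll_\epsilon H^{1+\epsilon}M^c\rho^{cN}$.
\end{corollary}

\begin{proof}
Write $g=\prod_ig_i^{k_i}$ with distinct irreducible $g_i$ of degrees $N_i$. The ideal $J$ is the intersection of the ideals $J[g_i^{k_i}]$.
Fix the $N_i$, the $k_i$, and dyadic ranges $\norm{g_i}\asymp M_i$ and $\sH(J[g_i^k])\asymp H_{i,k}$ for $1\le k\le k_i$.
By \eqref{eq: gauss} and Lemma \ref{lem: super}, there are $O((HM)^\epsilon)$ such choices, and
\[
\prod_iM_i\ll M,\qquad\prod_iH_{i,k_i}\ll H.
\]
There are $O(M_i^{N_i+1})$ forms $g_i$. By Proposition \ref{prop: irred} and Lemma \ref{lem: jets}, the number of possibilities for $J[g_i^{k_i}]$ is
\[
\ll M_i^{N_i+1}\cdot H_{i,1}M_i^{c-N_i}\rho^{cN_i}\prod_{k<k_i}\frac{H_{i,k+1}}{H_{i,k}}=H_{i,k_i}M_i^{c+1}\rho^{cN_i}.
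\]
Take the product over $i$.
\end{proof}

\section{Proof of Theorem \ref{thm: modules}}\label{sec: pfmod}

Fix an integer $k\ge n_0$. All degrees below are bounded in terms of $k$. The exponents $c$ may depend on $n_0$, but not on $k$.
Let $E$ be a member of the family with $D(E)\le D$.

\subsection{}
Let $\lambda_n$ be the length of a shortest nonzero vector of $E_n(\Z)$. For $n\ge n_0$,
\begin{equation}\label{eq: minima}
1\ll\lambda_{n+1}\ll\lambda_n,\qquad\lambda_n^{4n-n_0}\ll D.
\end{equation}
Indeed, the first inequality holds because $\sprod aa$ is nonzero with bounded denominator.
The second follows on multiplying by $t_0$, and the third is Minkowski's theorem.

In particular, $\lambda_k\ll D^{1/k}$. Hence, among the integers $n=k+j(d-2)$ with $0\le j<k$, there is one for which
\begin{equation}\label{eq: pigeon}
\lambda_n\ll D^{1/k^2}\lambda_{n+d-2}.
\end{equation}
Fix this $n$ and put $\lambda=\lambda_n$. Take a shortest vector of $E_n(\Z)$ and divide it in $E$ by a primitive form of the largest possible degree.
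We obtain $a\in E_m(\Z)$, with $0\le m\le n$ and $\norm a\ll\lambda$, which is divisible by no form of positive degree.

The map $b\mapsto\sprod ba$ identifies $E$, up to a shift, with an ideal $I$.
Locally $a=yu$ with $y\notin\pi\cA$, and $I=\cA\bar y$. We go through the three kinds of points in \S\ref{sec: order}.
At the first kind $I$ is cyclic, by the theory of elementary divisors. At the second kind $I=\cA$. At the third kind $I$ is either $\cA$ or the radical.

Thus, $\sprod aa$ is a rational multiple of $gf_1$, where $f_1\mid f$ and $g$ is the norm of the cyclic ideal $J=I+g\cA$.
The pair $(J,f_1)$ determines $I$, and hence the class of $E$. Moreover,
\begin{equation}\label{eq: g}
\deg g\le2dk,\qquad\norm g\ll\lambda^2\ll D^{2/k}.
\end{equation}

\subsection{}
Next we bound $\sH(J)$. Let $l=2m-\nu+e+n_0$, so that $I_l=\sprod{E_{m+e+n_0}}a$.
By Definition \ref{def: family} and \eqref{eq: minima},
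\[
H(I_l)\ll D\lambda^{4n+c}\ll D^2\lambda^c.
\]
Since $l\ge\deg(gf_1)+e$, we have $J_l=I_l+g\cA_{l-\deg g}$, and $I_l$ has codimension $2\deg f_1\le2d$ in $J_l$.
So $J_l$ is obtained from $I_l$ by adjoining at most $2d$ integral vectors of length $\norm g$. By Lemma \ref{lem: hilbert},
\begin{equation}\label{eq: HJ}
\sH(J)\ll H(J_l)\ll D^{2+c/k}.
\end{equation}

\subsection{}
Finally we show that $J$ is reduced. Let $g_1$ be an irreducible factor of $g$, and let $b\ne0$ be an integral element of $J[g_1]$ of degree $\deg g_1+d-2$.
Near $g_1=0$ we have $J[g_1]=\cA\bar y+g_1\cA$ and $g_1\mid\bar yy$. Therefore, $ba\in g_1E$.
The element $t_0^{n-m}ba/g_1$ is a nonzero vector of $E_{n+d-2}(\Z)$. Hence
\[
\lambda_{n+d-2}\ll\norm b\,\lambda/\norm{g_1}.
\]
By \eqref{eq: pigeon}, $J$ is $\rho$-reduced with $\rho\asymp D^{1/k^2}$.

Corollary \ref{cor: count}, together with \eqref{eq: g} and \eqref{eq: HJ}, now leaves $O(D^{2+c/k})$ possibilities for $J$.
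There are at most $2^d$ possibilities for $f_1$. Since $c$ is independent of $k$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm: main}}\label{sec: pfmain}

\subsection{}
We may assume that there is a point $W_0\in F(\Q)$ and that $q_0,q_1$ have integral Gram matrices.
Let $d=2r+3$, $\mathsf V=\Q^d$ and $q=t_0q_0+t_1q_1$.
Since $X$ is smooth, $\det q$ is squarefree and the vertex of a singular member does not lie on $X$ \cite{Re}.
Hence, locally on $\PP^1\times F$, each of $W_0$ and $W$ is a Lagrangian of a hyperbolic orthogonal summand of rank $2r$.

The orthogonal complement $W_0^\perp$ is a subbundle of degree $-r$ of the trivial bundle on $\PP^1$.
It is the direct sum of $W_0\otimes\cO$ and three line bundles. These are generated by integral vectors of forms $v_1,v_2,v_3$, of degrees $a_i\ge0$ with $\sum a_i=r$.
Let $G$ be their Gram matrix and put $e_i=r+1-a_i$. Locally $q$ is the sum of $G$ and a hyperbolic form.
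Thus, $\det G$ is a constant multiple of $\det q$, and \eqref{eq: hyp} becomes \eqref{eq: nonsplit}. We are in the situation of \S\ref{sec: order}.

Let $C$ be the Clifford algebra of $q$ over $\Q[t]$, with $\mathsf V$ placed in degree $1/2$ and with its natural integral structure.
It contains $\cA$ as a graded subalgebra. Denote by $*$ the anti-involution which fixes $\mathsf V$.
Let $w\in C$ be the product of a basis of $W$, and define $w_0$ likewise. The line spanned by $w$ is the fibre of $\cO_F(-1)$.
On $\PP^1\times F$ consider the subsheaves
\[
\cM=Cw,\qquad\cE=w_0Cw=\cE^0\oplus\cE^1
\]
of $C$. Here $\cE^\nu$ is the part with degrees $n+(r-\nu)/2$, $n\in\Z$, and we grade it by $n$.

\begin{lemma}\label{lem: spinor}
\begin{enumerate}
\item Each $\cE^\nu$ is a subbundle of $C$. Its restriction $E^\nu_W$ to $\PP^1\times\{W\}$ is a module of rank one in the sense of \S\ref{sec: statement}.
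The pairings come from a morphism $\cE^\nu\otimes\cE^\nu\to\cA(-\nu)\otimes\cO_F(-1)$.
\item The $\cA$-module $E_W^\nu$, up to shift, determines $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work over a local ring of $\PP^1\times F$. Split off a hyperbolic summand containing $W_0$, with complement $\Lambda$.
Then $C$ is the graded tensor product of $\operatorname{End}(\bigwedge W_0)$ and the Clifford algebra $C(\Lambda)$, and $w_0$ is an operator of rank one in the first factor.
Therefore, $w_0Cw_0=C(\Lambda)w_0$. Also, every graded $C$-module $\mathcal N$ has the form
\begin{equation}\label{eq: morita}
\mathcal N\simeq\textstyle\bigwedge W_0\otimes w_0\mathcal N.
\end{equation}
Since $W_0w_0=0$, the algebra $\cA$ acts on $w_0\mathcal N$ as the even part of $C(\Lambda)$.

By Witt's theorem, a product of reflections carries $W$ to $W_0$. (Move an orthogonal basis of one hyperbolic summand to the other, one vector at a time.
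If $q(x)=q(y)$ is a unit, then so is one of $q(x\pm y)$.)
So there is a product $\gamma$ of vectors of unit norm such that $\gamma w$ is a unit multiple of $w_0\gamma$. It follows that
\[
\cE=C(\Lambda)w_0\gamma,
\]
which is a direct summand of $C$. Since $\Lambda$ contains a vector of unit norm, each $\cE^\nu$ is free of rank one over $\cA$.

For sections $b$ and $a=a'w$ of $\cE^\nu$, define $\sprod ba$ by
\[
b\,a'^*=\sprod ba\,w_0.
\]
The left-hand side does not depend on $a'$, since $b\in Cw$ and $w^*=\pm w$. It scales inversely with $w$.
For $b=xw_0\gamma$ and $a=yw_0\gamma$, it equals $xy^*w_0$ times a unit independent of $x$ and $y$.
As $*$ induces conjugation on $\cA$, the pairing has the required local form. This proves the first part.

By \eqref{eq: morita} and the existence of an invertible odd element of $C(\Lambda)$, the functor $\mathcal N\mapsto(w_0\mathcal N)^\nu$ is locally an equivalence.
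Hence it is fully faithful on sheaves over $\PP^1$. Thus, $E_W^\nu$ determines the graded $C$-module $Cw$, which is free over $\Q[t]$ and so saturated.
Its part of lowest degree is $\Q w$, and $W=\{x\in\mathsf V\mid xw=0\}$.
\end{proof}

\subsection{}
For large $s\in\frac12\Z$, the sections of $\cE$ along $\PP^1$ which have degree $s$ in $C$ form a subbundle $\cV_s$ of $C_s\otimes\cO_F$.
Its rank is $4s+O(1)$ and its formation commutes with restriction to a point of $F$. Define $\cM_s$ in the same way.
Let $h$ be the Pl\"ucker class. For a vector bundle $\cV$ on $F$ put
\[
\chi(\cV)=-c_1(\cV)-\tfrac12\operatorname{rank}(\cV)\,h\in\operatorname{Pic}(F)\otimes\Q.
\]

\begin{lemma}\label{lem: degree}
For large $s$ we have $\chi(\cV_{s+1})=\chi(\cV_s)$ and $\chi(\cV_s)+\chi(\cV_{s+1/2})=h$.
\end{lemma}

\begin{proof}
Multiplication by a linear form coprime to $f$ embeds $\cV_s$ in $\cV_{s+1}$. The quotient is the restriction of some $\cE^\nu$ to a fibre $\{t\}\times F$.
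This bundle of rank four has a nondegenerate quadratic form with values in $\cO_F(-1)$. Hence $\chi$ vanishes on it, which gives the first relation.

Filter $\cM$ by the powers of the augmentation ideal of $\bigwedge W_0$. By \eqref{eq: morita}, the graded pieces are shifts of $\bigwedge^iW_0\otimes\cE$. Therefore,
\[
\chi(\cM_s)=\sum_{i=0}^r\binom ri\chi(\cV_{s+i/2})=2^{r-1}\bigl(\chi(\cV_s)+\chi(\cV_{s+1/2})\bigr).
\]
We may also filter $\cM$ by the length of words in $\mathsf V$. The graded pieces are then $\Q[t]\otimes\bigwedge^j(\mathsf V/W)\otimes\cO_F(-1)$, generated in degree $(r+j)/2$.
The bundle $\mathsf V/W$ has rank $k=r+3$ and first Chern class $h$. Hence
\[
\chi(\cM_s)=\sum_{j\equiv2s-r\ (2)}\Bigl(s+1-\frac{r+j}2\Bigr)\binom kj\Bigl(\frac12-\frac jk\Bigr)h.
\]
Since $k\ge3$, on either parity class we have $\sum\binom kj(j-k/2)=0$ and $\sum\binom kj(j-k/2)^2=2^{k-3}k$.
Thus, $\chi(\cM_s)=2^{k-4}h=2^{r-1}h$, and the second relation follows.
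\end{proof}

\subsection{}
For $W\in F(\Q)$, choose $w$ using a basis of $W\cap\Z^d$.
Give $E_W^\nu\subset C$ the induced integral structure, and the coefficient norm divided by $H(W)^{1/2}$.
We check that for each $\nu$ this is an admissible family.

Condition \eqref{M2} of Definition \ref{def: family} is inherited from $C$.
By Lemma \ref{lem: spinor}, in large degrees the pairing is a morphism of vector bundles on the projective variety $F$, with values in $\cO_F(-1)$.
Such a morphism is bounded at every place and integral at almost all primes. This gives condition \eqref{M1} in large degrees.
The other degrees follow on multiplying by a power of $t_0$.

The covolume of $(E_W^\nu)_n(\Z)$ is the height of the fibre of the corresponding $\cV_s$, divided by $H(W)^{\operatorname{rank}(\cV_s)/2}$.
This is a Weil height attached to $\chi(\cV_s)$. By Lemma \ref{lem: degree} and the functoriality of heights, for all large $n$ it is comparable to a single function $D(E_W^\nu)$, and
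\[
D(E_W^0)\,D(E_W^1)\asymp H(W).
\]
In particular, condition \eqref{M3} holds.

If $H(W)\le B$, then $D(E_W^\nu)\ll B^{1/2}$ for at least one $\nu$.
By Theorem \ref{thm: modules}, these modules lie in $O(B^{1+\epsilon})$ classes. By Lemma \ref{lem: spinor}, each class comes from at most one $W$ for each $\nu$.
Theorem \ref{thm: main} is proved. \qed

\end{document}
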